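\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\spr}{sp}
\newcommand{\p}{\varphi}
\newcommand{\inv}{^{-1}}
\newcommand{\Z}{\mathbb{Z}}

\title{Endomorphisms of hyperbolic groups:\\ quasiconvex cores and the computation of fixed points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
It is proved that every endomorphism of a hyperbolic group eventually maps the group into an invariant quasiconvex subgroup on which it is an injective quasi-isometric embedding, although the images of its iterates need not be finitely presented. This leads to an algorithm computing the fixed point subgroup of an arbitrary endomorphism of an arbitrary hyperbolic group. The twisted conjugacy problem and the orbit problem are shown to be decidable in the same generality. All the algorithms are uniform in the group.
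\end{abstract}

\section{Introduction}

In this paper hyperbolic groups may have torsion, and endomorphisms need be neither injective nor surjective.

The fixed point subgroup $\Fix\p$ of a free group automorphism was shown to be finitely generated by Gersten \cite{Ger} and Cooper \cite{Coo}, and Goldstein and Turner did the same for endomorphisms \cite{GT}. Computing generators turned out to be harder. For automorphisms it was achieved by Bogopolski and Maslakova \cite{BM}, using the train tracks of Bestvina and Handel \cite{BH}. Endomorphisms had to wait for Mutanguha's work of 2021 \cite{Mut}. Two related problems have a similar history. The \emph{twisted conjugacy problem} asks whether $g\inv u\p(g)=v$ for some $g$, and the \emph{orbit problem} asks whether $\p^k(u)=v$ for some $k\ge0$. In free groups they were solved for automorphisms in \cite{BMMV,Bri} and for endomorphisms in \cite{Log,CD}.

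Silva \cite{Sil} extended the argument of Goldstein and Turner to inverse transducers and applied it to virtually free groups. He closed with two questions: whether his theorems hold for hyperbolic groups, and whether $\Fix\p$ is computable in the virtually free case. Carvalho answered the second \cite{Car2}. He has also shown that one cannot decide whether a \emph{virtual} endomorphism of a free group has a nontrivial fixed point \cite{Car3}, so the transducer argument cannot be made effective on its own.

For automorphisms of hyperbolic groups, $\Fix\p$ is finitely generated by Paulin \cite{Pau} and quasiconvex by Neumann \cite{Neu}. Endomorphisms have been treated under additional hypotheses, such as bounded reduction \cite{Car1} or hyperbolicity of the images $\p^n(G)$ \cite{OT,LZ}. The obstacle is that these images can be as bad as any finitely generated subgroup of a hyperbolic group. They may all fail to be finitely presented and have undecidable membership problem.

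We remove this obstacle with a structure theorem. For every endomorphism $\p$ of a hyperbolic group $G$, some $\p^N(G)$ lies in a $\p$-invariant quasiconvex subgroup on which $\p$ is an injective quasi-isometric embedding (Theorem \ref{core}). This is a geometric strengthening of Sela's theorem that the kernels of the iterates stabilize \cite{Sel2,RW}. We then prove that \emph{$\Fix\p$ is computable, and the twisted conjugacy and orbit problems are decidable, for all endomorphisms of all hyperbolic groups} (Theorems \ref{orbit} and \ref{main}). As far as fixed subgroups are concerned, this settles the common generalization of Silva's two questions. The algorithms are exhaustive searches, and we obtain no complexity bounds.

Section 2 collects the results we quote. Section 3 deals with folding and train tracks in the presence of torsion, and the structure theorem is proved in Section 4. The orbit problem is solved in Section 5. It is used in Section 6 to show that certain attracting fixed points in the boundary admit finite descriptions which can be verified. In Section 7 these tell us which finite part of the Goldstein--Turner graph carries the fixed points. Section 8 contains an example and some questions.

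\section{Preliminaries}

We refer to \cite{BrH} for hyperbolic groups. A finite symmetric generating set is always fixed. We write $|g|$ for word length, $d$ for the word metric, $[x,y]$ for a geodesic, $(x|y)$ for the Gromov product at $1$, $\ell(g)=\lim|g^n|/n$, and $\ad(g)(x)=gxg\inv$. The boundary of a quasiconvex subgroup $V\le G$ is viewed inside $\partial G$. An endomorphism is \emph{undistorted} if it is injective with quasiconvex image. It is then a quasi-isometric embedding and extends to $\partial G$.

Our algorithms receive a finite presentation of $G$ and the images of the generators. There is a procedure which halts exactly on presentations of hyperbolic groups and returns a hyperbolicity constant \cite{Pap}. Hence the constants in the Morse lemma and in the local-to-global principle are computable. We can also solve the word and simultaneous conjugacy problems, compute orders and centralizers of finite sets, and decide whether two elements have a common nontrivial power.

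Another procedure halts exactly when a given finite set generates a quasiconvex subgroup \cite{Kap}. It yields distortion constants, and hence a presentation and a membership test. In particular, if an endomorphism is undistorted we can confirm this, by finding a presentation of the image and testing its relators in the domain. The word \emph{near} will mean within a distance computable from the data fixed at that point.

We use four further results.

\begin{theorem}[\cite{Sel3,RW}]\label{noeth}
Over a hyperbolic group, every system of equations in finitely many variables, with constants, is equivalent to a finite subsystem.
\end{theorem}

\begin{theorem}[\cite{RS,RW}; see also \cite{And}]\label{short}
Let $A$ be a finitely generated one-ended subgroup of a hyperbolic group $G$. There are only finitely many monomorphisms $A\to G$ up to conjugation in $G$ and precomposition with the modular group $\Mod(A)\le\Aut(A)$.
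\end{theorem}

Modular automorphisms restrict to conjugations on the edge groups and the rigid vertex groups of a JSJ decomposition of $A$. We need only the following consequence: unless $A$ is virtually a closed surface group, $\Mod(A)$ fixes the conjugacy class of some element of infinite order.

\begin{theorem}[\cite{DG,Neu}]\label{white}
Given a hyperbolic group $G$ and finite tuples $X,Y$ in $G$, one can decide whether some automorphism sends $X$ to $Y$, and compute a finite generating set for the stabilizer of $X$ in $\Aut(G)$. The subgroup fixed by finitely many automorphisms is quasiconvex.
\end{theorem}

The stabilizer of $X$ up to simultaneous conjugacy is computed in \cite{DG}. To get the form above, correct its generators by inner automorphisms and add the centralizer of $X$.

\begin{theorem}[\cite{Bow,Lev,Thu,BF}]\label{jsj}
Let $\alpha$ be an automorphism of a one-ended hyperbolic group $V$. After replacing $V$ by a characteristic subgroup of finite index, one of the following holds for $\Gamma=V\rtimes_\alpha\langle t\rangle$:
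\begin{itemize}
\item[(i)] $\alpha$ has finite order in $\Out(V)$;
\item[(ii)] $\Gamma$ is hyperbolic;
\item[(iii)] $\Gamma$ acts on a tree on which $V$ acts cocompactly with two-ended edge stabilizers, and for each vertex $v$ either $V_v$ is virtually free or $\Gamma_v$ has finite image in $\Out(V_v)$.
\end{itemize}
\end{theorem}

For virtual surface groups this is the Nielsen--Thurston classification, together with the hyperbolicity of pseudo-Anosov mapping tori. Otherwise one takes Bowditch's JSJ tree.

Actions on trees are without inversions. Suppose that a hyperbolic group $V$ acts cocompactly on a tree $T$ with finite or two-ended edge stabilizers. Fix a vertex $v_0$ and representatives $e$ of the edge orbits. Projecting paths of the Cayley graph to $T$, we see that
\begin{equation}\label{sep}
\text{if $xe$ separates $yv_0$ from $zv_0$, then $[y,z]$ passes near $xV_e$.}
\end{equation}
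The vertex stabilizers are quasiconvex. A point $\xi\in\partial V$ either lies in some $\partial V_v$, or corresponds to an end of $T$, to which the projection of $[1,\xi)$ converges \cite[Section 1]{Bow}. A point lying in the boundaries of the stabilizers of two distinct vertices lies in the boundary of an edge stabilizer.

Such actions can be listed, by listing finite graphs of finitely presented groups together with isomorphisms to $V$. We can compute in $T$, since membership in stabilizers is decidable. A map $f:T\to T$ is \emph{$\alpha$-equivariant} if $f(gx)=\alpha(g)f(x)$. Those sending vertices to vertices and edges to geodesics are given by finite data, and can be listed too.

\section{Trees with finite edge stabilizers}

Let $H$ be a finitely generated group whose finite subgroups have order at most $M$, acting cocompactly on a tree $T$ with finite edge stabilizers. For a finite connected graph of groups $Y$ with finite edge groups, put
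$$c(Y)=\sum_{e}\frac1{|Y_e|}-\sum_v\frac1{|Y_v|},\qquad\text{where }\frac1\infty=0.$$
Counts of this kind go back to Linnell \cite{Lin}. For $K\le H$, let $c(K)$ be the supremum of $c(Y)$ over the finite connected subgraphs $Y$ of the graph of groups $K\backslash T$. These numbers lie in $\frac1{M!}\Z$ and are at least $-1$. Adding an edge to $Y$ never decreases $c(Y)$, and leaves it unchanged exactly when $\pi_1(Y)$ is unchanged. So $c(K)$ is finite if and only if $K=\pi_1(Y)$ for some such $Y$, and then $c(K)=c(Y)$.

Let $\Sigma(K)$ be the set of $K$-orbits of vertices $v$ with $K_v$ infinite. These vertices lie in every $K$-invariant subtree.

\begin{lemma}\label{count}
Let $K\le H$ be finitely generated. If $K$ fixes no vertex, its minimal subtree has at most $6Mc(K)$ orbits of oriented edges starting at branch points. In any case $|\Sigma(K)|\le\max\{1,6Mc(K)\}$.
\end{lemma}

\begin{proof}
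In the quotient of the minimal subtree, share the term of each edge equally between its ends. A vertex with finite stabilizer and valence $n$ in the subtree then contributes $(n-2)/(2|K_v|)$. This is nonnegative, and at least $n/(6M)$ if $n\ge3$. A vertex with infinite stabilizer is a branch point, and contributes at least $1/(2M)$ for each orbit of oriented edges starting there.
\end{proof}

\begin{lemma}\label{fold}
Let $Y$ be a finite graph of groups with finite edge groups and Bass--Serre tree $S$. Let $\rho:\pi_1(Y)\to H$ be injective on vertex groups, with image $K$, and let $f:S\to T$ be $\rho$-equivariant and send vertices to vertices. Then $c(K)\le c(Y)$. If equality holds, distinct vertices of $Y$ with infinite groups give distinct elements of $\Sigma(K)$.
\end{lemma}

\begin{proof}
We fold as in \cite{Dun}, replacing each new vertex group at once by its image in $H$. Subdivide so that edges map to edges or to vertices, and collapse those of the second kind. If $f$ is not injective, two edges with a common origin have the same image. If they lie in the same orbit, we enlarge their edge group. Otherwise we enlarge their groups until they agree, and then identify the two edges. Every step has one of three effects on $Y$.

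(a) An edge group $E$ grows to $E'$, and the group $W\ge E$ at one end grows to $W'=\langle W,E'\rangle$. The change in $c$ is $\frac1{|E'|}-\frac1{|E|}+\frac1{|W|}-\frac1{|W'|}$. It is zero if $W=E$. Otherwise it is nonpositive, because $|E'|,|W|\ge2|E|$.

(b) An edge with group $E$ disappears, and two vertices with groups $W_1,W_2\ge E$ merge into one with group $W=\langle W_1,W_2\rangle$. The change is $-\frac1{|E|}+\frac1{|W_1|}+\frac1{|W_2|}-\frac1{|W|}$. It is nonpositive for the same reasons, and negative if $W_1$ and $W_2$ are both infinite.

(c) An edge with group $E$ disappears, and one vertex group $W\ge E$ grows. The change is at most $-\frac1{|E|}+\frac1{|W|}\le0$.

The process stops, since edge groups have order at most $M$. At that point $f$ and $\rho$ are injective, so we have reached a subgraph of $K\backslash T$ with fundamental group $K$.
\end{proof}

Taking for $Y$ a rose with trivial groups shows that $c(H)$ is less than the number of generators of $H$, whatever $T$ is.

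We call $K\le H$ \emph{full} if every $K_v$ is finite or equal to $H_v$.

\begin{lemma}\label{full}
A finitely generated full subgroup $K$ is quasi-isometrically embedded in $H$.
\end{lemma}

\begin{proof}
We may assume that $T$ has an edge, with midpoint $m$. By fullness there is a $K$-cocompact subtree $S$ containing this edge and all edges at vertices with $K_v$ infinite. Let $\pi:T\to S$ be the projection. Each $\pi(hm)$, $h\in H$, is a midpoint or a vertex with finite $K$-stabilizer. So $K$ acts on $\pi(Hm)$ with finite stabilizers and finitely many orbits.

For a generator $s$ of $H$, each edge overlaps only finitely many $H$-translates of $[m,sm]$. Hence the pairs $(\pi(hm),\pi(hsm))$ form finitely many $K$-orbits. Thus $h\mapsto\pi(hm)$ defines a coarsely Lipschitz retraction of $H$ onto $K$.
\end{proof}

By a \emph{splitting} we mean a minimal action, with finite edge stabilizers, on a tree which is not a point. Let $\alpha$ be an injective endomorphism of a hyperbolic group $V$. A \emph{train track map} for $\alpha$ is an $\alpha$-equivariant map $f$ of a splitting which sends vertices to vertices and whose iterates are all injective on each edge. Write $Df(e)$ for the first edge of $f(e)$. A \emph{turn} is a pair of oriented edges with a common origin. It is \emph{legal} if no iterate of $Df$ identifies them, and a path is legal if all its turns are.

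The map $Df$ is injective on the union of the $Df$-periodic orbits of oriented edges, because $\alpha$ is injective and the orders of the stabilizers are constant around a cycle of orbits. Hence an illegal turn is identified within $N_f$ steps, where $N_f$ is the number of orbits of oriented edges. In particular, legality and the train track property are decidable.

The next result is a version of \cite[Theorem 1.7]{BH}. We include a proof, as we allow torsion and do not assume surjectivity.

\begin{proposition}\label{tt}
Let $\alpha$ be an injective endomorphism of a hyperbolic group $V$ with more than one end. There are a splitting $T$ and an $\alpha$-equivariant map $f:T\to T$ such that one of the following holds:
\begin{itemize}
\item[(i)] $f(T)$ is a vertex;
\item[(ii)] $f$ sends edges to edges and permutes their orbits;
\item[(iii)] $f$ is a train track map with irreducible transition matrix, which stretches every edge uniformly by some $\lambda>1$ for an invariant metric.
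\end{itemize}
\end{proposition}

\begin{proof}
Consider the piecewise linear $\alpha$-equivariant self-maps $f$ of cocompact metric $V$-trees with finite edge stabilizers and no global fixed point. Such maps exist on a Stallings--Dunwoody tree, where the image of each vertex stabilizer is finite or one-ended and so fixes a vertex. Let $\lambda$ be the infimum of their Lipschitz constants.

For an invariant simplicial structure with edge orbits represented by $e_1,\dots,e_n$, let $A(f)_{ij}$ be the length which the path $f(e_j)$ spends in the orbit of $e_i$, divided by the length of $e_i$. The spectral radius satisfies
$$\lambda\le\spr A(f)\le\operatorname{Lip}f.$$
For the first inequality, take as new edge lengths a positive row vector $l$ with $lA(f)\le(\spr A(f)+\varepsilon)l$, and reparametrize $f$ at constant speed on each edge.

We show first that $\lambda$ is attained. Composing with a projection, we may assume that the tree is minimal. Call a point \emph{ordinary} if it has exactly two directions and its stabilizer fixes both. Erase the ordinary vertices, keeping one orbit if there are no others. By Lemmas \ref{count} and \ref{fold}, $n$ is now bounded in terms of $V$.

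Take a positive column vector $x$ with $A(f)x\le(\spr A(f)+\varepsilon)x$. For a generic point $p_i\in e_i$, let $A'_{ij}$ count the passages of $f(e_j)$ through the orbit of $p_i$. Its average over $p_i$ is $A(f)_{ij}$, so we can choose each $p_i$ with $(A'x)_i\le(A(f)x)_i$. Push the images of the vertices away from the translates of the $p_i$ onto vertices, and tighten. The new map has an integer matrix bounded by $A'$, so its spectral radius is at most $\spr A(f)+\varepsilon$.

The spectral radii of integer matrices of bounded size form a closed discrete set. Hence $\spr A(f)=\lambda$ for some $f$ sending vertices to vertices and edges to geodesics. Collapse a maximal proper subgraph invariant under $V$ and $f$. The matrix becomes irreducible or zero, and its spectral radius is still $\lambda$. If $\lambda=0$ we have (i), and if $\lambda=1$ we have (ii). Otherwise we use the Perron--Frobenius metric, and it remains to prove the train track property.

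Let $\mathcal K$ be the class of maps $g$, as in the first paragraph, which multiply the length of every path by $\lambda$ and have the following property: for each nondegenerate segment $J$, the translates of the sets $g^k(J)$ cover the tree. Then $f\in\mathcal K$, because the iterates of $J$ eventually contain a vertex, and later a whole edge. For $g\in\mathcal K$ and any invariant simplicial structure, $A(g)$ is irreducible with spectral radius $\lambda$. So $g$ is locally injective at ordinary points, since otherwise tightening an edge would give a spectral radius below $\lambda$.

Suppose that $g^k$ is not locally injective at an ordinary point $x$, with $k$ minimal over all $g\in\mathcal K$. Then $k\ge2$, and the directions at $x$ go to two distinct directions at $y=g^{k-1}(x)$ which are identified by $g$. In particular $y$ is not ordinary. Fold equivariantly initial segments of these two directions, short enough to miss the orbit of $x$, and write $g=g_1p$ where $p$ is the fold. Thanks to $g_1$, the new tree has finite edge stabilizers, and it has no global fixed point since $\lambda>0$. The map $g'=pg_1$ satisfies $g'p=pg$, so it lies in $\mathcal K$. But $(g')^{k-1}$ is not locally injective at the ordinary point $p(x)$, contradicting minimality.
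\end{proof}

We shall pass repeatedly from a group to an infinite vertex stabilizer of one of its splittings. By accessibility this can be done only finitely often. Indeed, each further step refines the first splitting and increases its value of $c$.

\section{A quasiconvex core}

Let $\p$ be an endomorphism of a hyperbolic group $G$. By Theorem \ref{noeth} there is $n$ such that every endomorphism killing $\ker\p^n$ also kills $\ker\p^{n+1}$. Hence $\p$ is injective on $H=\p^n(G)$.

Although $H$ need not be finitely presented, its finite subgroups have bounded order. So it acts cocompactly on a tree $T$ with finite edge stabilizers and finitely generated vertex stabilizers which are finite or one-ended \cite{Lin}. If $H_v$ is infinite, then $\p(H_v)$ fixes a unique vertex $\sigma(v)$. This induces a self-map of the finite set $\Sigma(H)$, and we call $v$ \emph{periodic} if its orbit is periodic for this map.

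\begin{lemma}\label{onto}
If $v$ is periodic, then $\p(H_v)=H_{\sigma(v)}$.
\end{lemma}

\begin{proof}
Put $A=H_v$. For suitable $q\ge1$ and $h\in H$, the endomorphism $\psi=\ad(h)\p^q$ of $G$ maps $A$ injectively into itself. Since $\p$ is injective on $H$, it suffices to show that $\psi(A)=A$. If $A$ is virtually a closed surface group, this follows from the Euler characteristic.

Otherwise, Theorem \ref{short} gives $b\in A$ of infinite order such that the elements $\psi^k(b)$ lie in finitely many conjugacy classes of $G$. Say $\psi^j(b)=g\psi^i(b)g\inv$ with $i<j$. Put $z=\psi^{i+n}(b)$ and $a=\psi^n(g)\in H$. Then $aza\inv=\psi^{j-i}(z)\in A$. As $v$ is the only vertex fixed by $z$, we get $a\in A$. So $\chi=\ad(a\inv)\psi^{j-i}$ maps $A$ injectively into itself and fixes $z$.

Let $W$ be a closed surface group of genus two, and let $w$ generate a maximal cyclic subgroup of $W$. The amalgam $G'=G*_{z=w}W$ is hyperbolic by \cite{BF}. Its subgroups
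$$A_k=\chi^k(A)*_{z=w}W\qquad(k\ge0)$$
are finitely generated, one-ended and mutually isomorphic. By Theorem \ref{short}, $yA_ky\inv=A_l$ for some $k<l$ and $y\in G'$.

In the Bass--Serre tree of $G'$, the element $y$ carries the minimal subtree of $A_k$ to that of $A_l$. The vertices of type $W$ in the latter form a single $A_l$-orbit, so we may assume that $y\in W$. Then $A_k=A_l$, and intersecting with $G$ gives $\chi^k(A)=\chi^l(A)$. Hence $\chi(A)=A$, and so $\psi(A)=A$.
\end{proof}

Taking $H=G$ recovers the known fact that injective endomorphisms of one-ended hyperbolic groups are automorphisms, due to Sela \cite{Sel1} in the torsion-free case. We can now prove our first main result.

\begin{theorem}\label{core}
Let $\p$ be an endomorphism of a hyperbolic group $G$. Then:
\begin{itemize}
\item[(i)] there are $N\ge0$ and a quasiconvex subgroup $L$ such that $\p^N(G)\le L$, $\p(L)\le L$, and $\p|_L$ is undistorted;
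\item[(ii)] such $N$ and $L$ can be computed;
\item[(iii)] the stable image $Q=\bigcap_k\p^k(G)$ is quasiconvex, and $\p$ restricts to an automorphism of $Q$.
\end{itemize}
\end{theorem}

\begin{proof}
(i) For $K\le H$, let $K^+$ be generated by $K$ and all the $H_v$ with $v$ periodic and $K_v$ infinite. Define
$$L_0=H,\qquad L_{m+1}=\p(L_m^+).$$
The operation $K\mapsto K^+$ preserves inclusions and finite generation. So each $L_m$ is finitely generated, and $\p(L_m)\le L_{m+1}\le L_m$. In particular $\p^{n+m}(G)\le L_m$.

Take a finite subgraph of $L_m\backslash T$ with fundamental group $L_m$, and enlarge the infinite groups at periodic vertices to the whole $H_v$. This does not change $c$. Through $\p$, the new fundamental group maps onto $L_{m+1}$, injectively on vertex groups. The images of the vertex groups fix vertices of $T$, so Lemma \ref{fold} applies. It gives $c(L_{m+1})\le c(L_m)$, and shows that in case of equality the map $\Sigma(L_m)\to\Sigma(L_{m+1})$ induced by $\sigma$ is injective.

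The sequence $c(L_m)$ is eventually constant, and $|\Sigma(L_m)|$ is bounded by Lemma \ref{count}. Hence these maps are eventually bijective. For large $m$, every vertex with infinite $L_m$-stabilizer is therefore an $L_m$-translate of some $\sigma(v)$, where $v$ is periodic and has infinite $L_{m-1}$-stabilizer. By Lemma \ref{onto}, $H_{\sigma(v)}=\p(H_v)\le L_m$.

Thus $L_m$ is full for all $m$ beyond some $m_0$, and then $L_{m+1}=\p(L_m)$. Put $L=L_{m_0}$ and $N=n+m_0$. By Lemma \ref{full}, $\p(L)$ is quasi-isometrically embedded in $H$, and hence in $L$. So $\p:L\to L$ is an injective quasi-isometric embedding. Since $\p^N:G\to L$ is Lipschitz, there are constants with
$$|x|_L\le C\,|\p^N(x)|_L\le C'\,|x|_G\qquad(x\in L).$$
Therefore $L$ is quasiconvex in $G$.

(ii) Each condition in (i) can be confirmed when it holds, so an exhaustive search succeeds.

(iii) We have $Q=\bigcap_mL_m$. Hence $Q$ is full, and $\p(Q)=Q$ by injectivity on $L$. The $L_m$-stabilizer of a given vertex or edge equals its $Q$-stabilizer for large $m$. Therefore two vertices or edges which are equivalent under every $L_m$ are equivalent under $Q$. So each finite subgraph of $Q\backslash T$ embeds, with the same groups, in $L_m\backslash T$ for large $m$. It follows that $c(Q)\le c(L)$, and $Q$ is finitely generated. By Lemma \ref{full} it is quasi-isometrically embedded in $H$, hence in $L$, and hence in $G$.
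\end{proof}

We call $L$ a \emph{core} of $\p$. For free groups, part (iii) is due to Imrich and Turner \cite{IT}.

\section{Orbits}

We say that $g$ \emph{diverges effectively} under $\alpha$ if we have an algorithm which, given $n$, bounds the integers $k\ge0$ with $\ell(\alpha^k(g))\le n$.

\begin{proposition}\label{grow}
There is a procedure which, given an automorphism $\alpha$ of a hyperbolic group $G$, halts exactly when $\alpha$ has infinite order in $\Out(G)$, and then returns an effectively divergent element.
\end{proposition}

\begin{proof}
It suffices to find $\beta=\ad(h)\alpha^q$ with $q\ge1$, a quasiconvex $V$ with $\beta(V)=V$, and an element of $V$ diverging effectively under $\beta|_V$. Write $\Gamma=V\rtimes\langle t\rangle$, where $tgt\inv=\beta(g)$. We search for such data together with one of three certificates.

\smallskip
\emph{(a) A confirmation that $\Gamma$ is hyperbolic, and $g\in V$ of infinite order.} If $\ell(\beta^k(g))\le n$, then $\beta^k(g)$ is conjugate in $V$ to a member $g'$ of a computable finite set. The centralizer of $g$ in $\Gamma$ is virtually $\langle g\rangle$, so it lies in $V$. Hence $k$ is the $t$-exponent of any conjugator from $g$ to $g'$, and can be computed.

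\smallskip
\emph{(b) A train track map $f$ as in Proposition \ref{tt}(iii).} Some $f^k(e)$ crosses edges $e'$ and $ge'\ne e'$ in the same direction. Then $g$ has a legal axis, so $\beta^k(g)$ has translation length on $T$ equal to $\lambda^k$ times that of $g$.

\smallskip
\emph{(c) An element $g\in V$ with $\ell(\beta^k(g))$ unbounded, and a sequence $t=t_0,t_1,\dots,t_m=gtg\inv$ in $Vt$ whose consecutive terms commute.} With $z_i=t_{i-1}t_i\inv$ we get
$$\beta^k(g)=z_1^k\cdots z_m^kg.$$
We show that unboundedness is decidable and implies effective divergence. Consider any cyclic expression $z_1^ka_1\cdots z_m^ka_m$. As $\beta^{\pm1}$ are Lipschitz, we may restrict $k$ to the multiples of any fixed integer. Doing so, we can delete the $z_i$ of finite order, and merge two adjacent powers whenever $z_i$ and $a_iz_{i+1}a_i\inv$ have a common nontrivial power. When no more reductions apply, the expression may be constant, or lie in a fixed two-ended group, and then $\ell$ is bounded or explicitly linear in $k$. Otherwise, for large $k$, its periodic repetition is a uniform quasigeodesic by the local-to-global principle. Then $\ell\ge\varepsilon k-C$ with computable $\varepsilon>0$ and $C$.

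\smallskip
Suppose now that $\alpha$ has infinite outer order. We must show that a certificate exists. Starting from $V=G$, apply Proposition \ref{tt} or Theorem \ref{jsj}. Infinite outer order persists in a characteristic subgroup of finite index of a one-ended group, since that subgroup has finite centralizer. We obtain (a), or (b), or an action of $\Gamma$ on a $V$-cocompact tree. For the last alternative, note that when $\beta$ is an automorphism, case (i) of Proposition \ref{tt} cannot occur and the map in case (ii) is bijective.

If some element of some $\Gamma_v$ has infinite order in $\Out(V_v)$, we replace $V$ by $V_v$ and repeat. This stops by accessibility, because after one use of Theorem \ref{jsj} all the groups are virtually free. So, after replacing $\beta$ by a power, we may assume that each edge is fixed by an element $t_e\in Vt$, and each vertex $v$ by an element $t_v\in Vt$ centralizing $V_v$. Composing $\beta$ with an inner automorphism, we arrange that $t=t_{v_0}$.

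As $\beta$ has infinite outer order, the usual Bestvina--Paulin limiting argument gives $g\in V$ with $\ell(\beta^k(g))$ unbounded. If $v$ is an end of $e$, then $t_e\in V_vt_v$ commutes with $t_v$. Following the path from $v_0$ to $gv_0$, with $t_{gv_0}=gtg\inv$, we obtain (c).
\end{proof}

Proposition \ref{grow} gives no control over a prescribed element. We gain such control by showing that a finite piece of an orbit determines $\alpha^k$ on an invariant quasiconvex subgroup.

\begin{lemma}\label{window}
Given $\alpha\in\Aut(G)$ and $u\in G$, one can compute $m\geq 0$ and a quasiconvex subgroup $R\ni u$ with $\alpha(R)=R$, and decide whether $\alpha|_R$ has finite order in $\Out(R)$. If it does not, then for each $n$ the set
$$\{(k,x)\in\Z\times G:\ |x\inv\alpha^{k+i}(u)x|\le n\text{ whenever }|i|\le m\}$$
is finite and computable.
\end{lemma}

\begin{proof}
Let $X_m=(\alpha^i(u))_{|i|\le m}$, and let $S_m$ be its stabilizer in $\Aut(G)$. By Theorem \ref{noeth}, for large $m$ the group $S_m$ fixes the whole orbit of $u$, so it is normalized by $\alpha$. Its fixed subgroup $R$ then satisfies $\alpha(R)=R$, and is quasiconvex by Theorem \ref{white}. By the same theorem, a search finds some $m$ and some quasiconvex $R\ni u$ which is fixed pointwise by $S_m$ and satisfies $\alpha(R)=R$. Finite outer order can be confirmed directly, and infinite outer order by Proposition \ref{grow}.

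Assume the latter. For each tuple $Y$ of $2m+1$ elements of length at most $n$, find an automorphism $\psi_Y$ sending $X_m$ to $Y$, if there is one. If $(k,x)$ is in our set, then
$$\ad(x\inv)\alpha^k|_R=\psi_Y|_R$$
for one of these. Proposition \ref{grow}, applied to $\alpha|_R$ and its inverse, bounds $|k|$. Since $\Out(R)$ is infinite, $R$ is non-elementary and has finite centralizer. So for each $k$ and $Y$ there are finitely many $x$, and we can compute them.
\end{proof}

\begin{theorem}\label{orbit}
Given an endomorphism $\p$ of a hyperbolic group $G$ and $u,v\in G$, one can decide whether $\p^k(u)=v$ for some $k\ge0$.
\end{theorem}

\begin{proof}
Suppose first that $\p$ is an automorphism, and apply Lemma \ref{window}. If the outer order on $R$ is infinite, take $x=1$ and $n=\max_{|i|\le m}|\p^i(v)|$. Otherwise we find $q\ge1$ and $z\in R$ with $\p^q|_R=\ad(z)$, and must solve finitely many equations $z^ku'z^{-k}=v$. Either a nonzero power of $z$ commutes with $u'$, or $|z^ku'z^{-k}|\ge\varepsilon k-C$ with computable constants, and we can tell which. In both cases finitely many $k$ remain.

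In general, test $k<N$ and replace $u$ by $\p^N(u)$. Passing to a core, we may assume that $\p$ is undistorted. Now run two searches. The first looks for $j$ with $v\notin\p^j(G)$, which forces $k<j$. The second looks for a quasiconvex $Q'\ni v$ with $\p(Q')=Q'$. By injectivity a solution then requires $u\in Q'$, and we are in the automorphism case. One of the searches succeeds by Theorem \ref{core}(iii).
\end{proof}

\section{Infinite fixed points}

Let $\alpha$ be an undistorted endomorphism of $G$. We call $\xi\in\partial G$ \emph{expanding} if $\alpha(\xi)=\xi$ and $|\alpha(x)|-|x|\to+\infty$ as $x\to\xi$ along a geodesic ray. Thus $\alpha$ pushes the ray forward along itself by amounts tending to infinity. The property passes to powers of $\alpha$, and to invariant quasiconvex subgroups having $\xi$ in their boundary. An inner automorphism has no expanding points, so neither has an automorphism of finite outer order.

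We first describe expanding points by means of train tracks. Let $f$ be a train track map for $\alpha|_V$, and let $[\,\cdot\,]$ denote tightening of paths. A \emph{system of blocks} is a union of finitely many $V$-orbits of nontrivial reduced edge paths such that, for each block $\rho$, the path $[f(\rho)]$ is a block with the same first and last edges as $f(\rho)$. A \emph{seed} is a nontrivial path $\tau$ from a vertex $y$ to $f(y)$ such that:
\begin{itemize}
\item $\tau$ is a concatenation of edges and blocks meeting at legal turns;
\item the turn between $\tau$ and $[f(\tau)]$ is legal.
\end{itemize}
These conditions are decidable. They ensure that $\tau[f(\tau)][f^2(\tau)]\cdots$ is a reduced ray, in which $[f^k(\tau)]$ begins with $Df^k(e)$, where $e$ is the first edge of $\tau$. The following lemma adapts the splitting arguments of \cite[Section 4]{BFH} to trees which need not be locally finite.

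\begin{lemma}\label{seed}
Let $f$ be as in Proposition \ref{tt}(ii) or (iii), and let $\xi\in\partial V$ be an expanding point corresponding to an end of $T$. After an invariant subdivision of $T$, this end is that of the ray generated by a seed.
\end{lemma}

\begin{proof}
In case (ii) put $\lambda=1$. Let $P$ be the ray from $v_0$ to the end. Since $\alpha(\xi)=\xi$, the path $f(P)$ converges to the same end, so it covers a tail of $P$. Moreover:
\begin{equation}\label{fwd}
\text{for $e$ far along $P$, each edge of $f(e)\cap P$ comes strictly after $e$.}
\end{equation}
Indeed, write the two edges as $xe_1$ and $x'e_2$, with $e_1,e_2$ orbit representatives. Then $x$ is near $[1,\xi)$ and $x'$ is near $\alpha(x)$, so $|x'|-|x|$ is large. Now use (\ref{sep}).

If a tail of $P$ is legal, $[y,f(y)]$ is a seed for any vertex $y$ far along $P$. Otherwise write $P=I_0I_1\cdots$ as a concatenation of maximal legal segments, and let $p_i$ be the initial vertex of $I_i$.

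For an edge $e$ far along $P$, let $j(e)$ be the least $j$ with $e\subseteq f(I_j)$. This function is nondecreasing along $P$. It increases strictly at each $p_i$, since the $f(I_j)$ are legal. By (\ref{fwd}), its value $j_i$ on the first edge of $I_i$ is less than $i$. So $i-j_i$ is eventually a constant $s\ge1$, and $I_{i+s}\subseteq f(I_i)$ for large $i$. From now on $i$ is large.

It follows that $f$ identifies segments of some length $\varepsilon_i\ge0$ on the two sides of $p_i$, and that
$$|I_{i+s}|=\lambda(|I_i|-\varepsilon_i-\varepsilon_{i+1}).$$
As all the turns at the $p_i$ are illegal, $\varepsilon_{i+ks}>0$ for infinitely many $k$. This rules out $\lambda=1$, where all lengths are integers. Put
$$r_i=\sum_{k\ge0}\lambda^{-k}\varepsilon_{i+ks}>0,$$
and let $\rho_i$ be the subpath of $P$ with centre $p_i$ and radius $r_i$. Then $r_i+r_{i+1}\le|I_i|$ and $[f(\rho_i)]=\rho_{i+s}$. Two points of $\rho_i$ at the same distance $r<r_i$ from $p_i$ are identified by some iterate of $f$, whereas the endpoints never are.

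We claim that the $\rho_i$ lie in finitely many $V$-orbits. Since $\alpha$ is injective and edge stabilizers are finite, for each $k$
\begin{equation}\label{pairs}
\text{the pairs $(e,e')$ such that $f^k(e)$ and $f^k(e')$ share an edge form finitely many orbits.}
\end{equation}
In particular the $\varepsilon_i$, and hence the $r_i$, are bounded. Let two points leave $p_i$ along the halves of $\rho_i$ at the same speed. They occupy successively a bounded number of pairs of edges. We show by induction that the $j$-th pair lies in a finite set of orbits independent of $i$.

The first pair satisfies (\ref{pairs}) with $k=N_f$. The $j$-th pair determines the path joining its two edges, the unique illegal turn on that path, and hence the positions of the two points when the next pair is entered. So there are finitely many orbits of such positions, and they are identified by some $f^k$ with $k$ independent of $i$. The next two directions are eventually identified, and therefore are identified by $f^{k+N_f}$. Now (\ref{pairs}) applies to the next pair, completing the induction.

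The last pair determines $\rho_i$. Otherwise one such path would lie in the interior of another with the same centre, and its endpoints would eventually be identified. This proves the claim.

The translates of the endpoints of the $\rho_i$ form an $f$-invariant set with finitely many orbits. Subdivide there. The translates of the $\rho_i$ become a system of blocks, and if $y$ is the initial vertex of $\rho_i$, then $[y,f(y)]$ is a seed.
\end{proof}

For $\Lambda\subseteq\partial G$, let $C(\Lambda)$ be the union of the geodesic rays from $1$ to points of $\Lambda$. A \emph{guide} for $\alpha$ is a nonempty set $\Lambda$ with $\alpha(\Lambda)\subseteq\Lambda$, equipped with:
\begin{itemize}
\item[(G1)] a constant $\nu$, and an algorithm listing elements of $G$ which lie within $\nu$ of $C(\Lambda)$ and accumulate at every point of $\Lambda$;
\item[(G2)] an algorithm which, given $n$, bounds $d(y,\alpha(y))$ for all $y\in[1,x]$ and all $x\in C(\Lambda)$ with $d(x,\alpha(x))\le n$.
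\end{itemize}
For (G2) it is enough to bound $|x|$. The boundary of a given infinite quasiconvex subgroup always comes with (G1).

\begin{theorem}\label{guides}
Given an undistorted endomorphism $\alpha$ of $G$, one can list a sequence of guides whose union contains all expanding points and the endpoints of all elements of infinite order in $\Fix\alpha$.
\end{theorem}

\begin{proof}
We describe four kinds of guides, each given by finite data whose validity can be confirmed. Here $V$ is an infinite quasiconvex subgroup with $\alpha(V)\le V$. When $\alpha(V)=V$ we write $\Gamma=V\rtimes_\alpha\langle t\rangle$.

\smallskip
\emph{(a) $V$ is cyclic and fixed pointwise.} Take $\Lambda=\partial V$. The displacement is computably bounded on $C(\Lambda)$.

\smallskip
\emph{(b) $\alpha(V)=V$ and $\Gamma$ is hyperbolic.} Take $\Lambda=\partial V$. If $x\in V$ and $d(x,\alpha(x))\le n$, then $x\inv tx$ lies in a computable finite set. The centralizer of $t$ is virtually $\langle t\rangle$, so it meets $V$ in a finite group. Hence there are finitely many such $x$, and we can compute them.

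\smallskip
\emph{(c) A train track map for $\alpha|_V$, with a seed.} The edges $e_k=Df^k(e)$ occur in order along the ray of the seed. Find $i$, $q\ge1$ and $b\in V$ with $e_{i+q}=be_i$. Then $e_{i+kq}=x_ke_i$, where $x_0=1$ and $x_{k+1}=\alpha^q(x_k)b$. Hence
$$x_k\inv x_{k+1}=\theta^k(b),\qquad\text{where }\theta=\ad(b\inv)\alpha^q.$$
We also require that $b$ is not $\theta$-periodic, which is decidable by Theorem \ref{orbit}.

By (\ref{sep}), the $x_k$ lie near a ray $[1,\xi)$, and $x_{k+1}$ lies near $[x_k,x_{k+2}]$. As $\alpha(x_k)e_{i+1}=e_{i+1+kq}$, we have $\alpha(\xi)=\xi$. Take $\Lambda=\{\xi\}$. The $x_k$ provide (G1).

Let $x\in[1,\xi)$ satisfy $d(x,\alpha(x))\le n$. It is near some $[x_k,x_{k+1}]$. Being near $\alpha^q(x)$, it is also near $[x_{k+1},x_{k+2}]$, and so it is near $x_{k+1}$. Applying $\alpha^q$ again, it is near $x_{k+2}$. Thus $\theta^{k+1}(b)$ lies in a computable finite set. The orbit of $b$ has no repetitions, since $\theta$ is injective, so Theorem \ref{orbit} bounds $k$. This bounds $|x|$.

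\smallskip
\emph{(d) $\alpha(V)=V$, and $\Gamma$ acts on a $V$-cocompact tree with two-ended edge groups $V_e$, on which $t$ has an axis.} We specify an edge $e$ of the axis and $u\in V_e$ of infinite order. We require that the subgroup $R$ given by Lemma \ref{window}, for $\alpha|_V$ and $u$, is one on which $\alpha$ has infinite outer order. Take $\Lambda=\partial R$.

Let $x\in V$ satisfy $d(x,\alpha(x))\le n$. The segment
$$[xv_0,txv_0]=x\,[v_0,\ x\inv\alpha(x)\,tv_0]$$
contains a fundamental segment of the axis, and hence some edge $t^ke$. So $x\inv t^ke$ lies in a computable finite set of edges. In the stabilizer of this edge, $x\inv\alpha^k(u)x$ generates a subgroup of index $[V_e:\langle u\rangle]$. Its length is therefore computably bounded. Since $x$ is near $\alpha^i(x)$ for $|i|\le m$, the same holds for $x\inv\alpha^{k+i}(u)x$. Lemma \ref{window} now bounds $|x|$.

\smallskip
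Let $\xi$ be expanding. We show that it lies in one of these guides, starting with $V=G$ and keeping $\xi\in\partial V$.

Suppose that $V$ has more than one end, and apply Proposition \ref{tt}. If $\xi\in\partial V_v$, then also $\xi=\alpha(\xi)\in\partial V_{f(v)}$. So $f(v)=v$, and we replace $V$ by $V_v$. This always happens in case (i). Otherwise Lemma \ref{seed} provides a seed. If $b$ were $\theta$-periodic, $d(x_k,\alpha^q(x_k))$ would be bounded, which is impossible as $\xi$ is expanding. So $\xi$ lies in a guide of kind (c).

Suppose that $V$ is one-ended. Then $\alpha(V)=V$ and Theorem \ref{jsj} applies. Case (i) is impossible, and case (ii) gives a guide of kind (b). In case (iii), note that $\xi$ is not an endpoint of an element of $V$. Otherwise its stabilizer would be a two-ended invariant subgroup, on which $\alpha$ has finite outer order. So if $\xi\in\partial V_v$, then $tv=v$. In that case $V_v$ must be virtually free, and we replace $V$ by it.

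There remains the case where $\xi$ corresponds to an end of the tree, fixed by $t$. Suppose that $t$ fixes a vertex. It then fixes the edges $e_1,e_2,\dots$ of a ray to that end. Let $m_i$ be a centre of the ideal triangle formed by $\xi$ and $\partial V_{e_i}$. These triangles are $\alpha$-invariant, so $d(m_i,\alpha(m_i))$ is bounded. By (\ref{sep}), the $m_i$ lie near $[1,\xi)$ and tend to $\xi$, a contradiction.

Hence $t$ has an axis leading to this end. Choose $e$, $u$ and $R$ as in (d). The ray $[1,\xi)$ passes near the axes of elements $\alpha^k(u)\in R$ at points tending to $\xi$, so $\xi\in\partial R$. As $\xi$ is expanding, $\alpha|_R$ has infinite outer order, and we have a guide of kind (d).

As in Proposition \ref{grow}, the group $V$ is replaced only finitely often.
\end{proof}

\section{The fixed point subgroup}

The \emph{Goldstein--Turner graph} of $\p$ has vertex set $G$ and, for each generator $a$, an edge labelled $a$ from $w$ to $a\inv w\p(a)$. A path from $w$ whose label represents $x$ ends at a vertex of length
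$$D_w(x)=|x\inv w\p(x)|=d(x,F_w(x)),\qquad\text{where }F_w(x)=w\p(x).$$
The finiteness arguments of \cite{Coo,GT,Sil} rest on the fact that, outside a finite region, the relevant paths cannot branch. What has to be computed is how far such a path can travel before it returns.

\begin{proposition}\label{bound}
Given an undistorted endomorphism $\p$ of $G$ and $r\ge0$, one can compute $r'$ with the following property: if $D_w(1)\le r$ and $D_w(g)\le r$, then $D_w\le r'$ on every geodesic $[1,g]$.
\end{proposition}

\begin{proof}
The $F_w$ are quasi-isometric embeddings with constants independent of $w$, and $D_w$ changes by at most $\mu=1+\max_a|\p(a)|$ along an edge. The constants $\kappa_0\le\kappa_1\le\cdots$ below are computable from $G$, $\p$ and $r$ alone. We choose $r_1\ge r$ large compared with $\mu$ and all of them.

By the Morse lemma, $F_w$ sends each vertex $x$ of $[1,g]$ within $\kappa_0$ of a vertex $x'$ of $[1,g]$. Consider a maximal subsegment on which $D_w>r_1$. Along it, $x'$ stays on the same side of $x$, since $d(x,x')$ is large and $x'$ moves by bounded steps. Reversing the geodesic if necessary, we may assume that $x'$ comes after $x$.

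Translate the first vertex $x_0$ of the subsegment to $1$, replacing $w$ by $x_0\inv w\p(x_0)$. We now have $r_1<|w|\le r_1+\mu$, and a geodesic $[1,z]$ which passes within $\kappa_0$ of $w$ and satisfies $D_w(z)\le r$. Call such a geodesic a \emph{run}. Its \emph{head} is the maximal initial segment on which $D_w>r_1$. There are finitely many choices of $w$, so it suffices to fix $w$ and bound $D_w$ on all heads. Write $F=F_w$, $D=D_w$ and $\alpha=\ad(w)\p$, so that $F(x)=\alpha(x)w$.

The map $F$ sends every run into its own $\kappa_1$-neighbourhood, and each vertex $x$ of a head satisfies
\begin{equation}\label{push}
D(x)>r_1\quad\text{and}\quad|F(x)|\ge|x|+D(x)-2\kappa_1.
\end{equation}
Let $\Omega$ be the set of geodesics $[1,y]$ on which every vertex $x$ satisfies (\ref{push}), and also satisfies $d(F(x),[1,y])\le\kappa_1$ if $|F(x)|+\kappa_1\le|y|$. This set is decidable, is closed under taking initial segments, and contains all heads. If it is finite, we shall discover this and are done.

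Suppose that $\Omega$ is infinite. By K\"onig's lemma it contains all initial segments of some ray $[1,\xi)$. This ray passes within $\kappa_1$ of $w$, and $\alpha(\xi)=\xi$. If $D\to\infty$ along it, then $\xi$ is expanding by (\ref{push}). Otherwise $x\inv\alpha(x)$ takes the same value at infinitely many of its vertices $x_1,x_2,\dots$, and the elements $x_ix_1\inv\in\Fix\alpha$ tend to $\xi$. Then $\xi$ is in the limit set of $\Fix\alpha$, in which the endpoints of elements of infinite order are dense.

In both cases, some guide $\Lambda$ listed by Theorem \ref{guides} contains a point $\eta$ with $(\eta|w)\ge|w|-\kappa_2$. By examining the elements listed in (G1) of length greater than $|w|+\nu$, we eventually find a guide for which we know that
\begin{equation}\label{close}
(\eta|w)\ge|w|-\kappa_3\quad\text{for some }\eta\in\Lambda.
\end{equation}
We run this search in parallel with the test for finiteness of $\Omega$. It remains to bound $D$ on heads, given a guide satisfying (\ref{close}).

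Let $[1,z]$ be a run. Choose $\eta\in\Lambda$ maximizing $(z|\eta)$ to within $1$, and let $m$ be the vertex of $[1,z]$ at distance $\lfloor(z|\eta)\rfloor$ from $1$. By (\ref{close}), $|m|\ge|w|-\kappa_4$.

Suppose that $m$ lies in the head. As $m$ is uniformly close to $[1,\eta)$, the point $F(m)$ is within $\kappa_5$ of $[w,1]\cup[1,\alpha(\eta))$. By (\ref{push}), $|F(m)|\ge|m|+r_1-2\kappa_1$, so $F(m)$ is not within $\kappa_5$ of $[w,1]$. It is therefore close to both $[1,\alpha(\eta))$ and $[1,z]$, and
$$(z|\alpha(\eta))\ge|F(m)|-\kappa_6>(z|\eta)+1.$$
Since $\alpha(\eta)\in\Lambda$, this contradicts the choice of $\eta$.

So the head lies in $[1,m]$, and is near $[1,\eta)$. Its last vertex satisfies $D\le r_1+\mu$. Now (G2) gives the required bound.
\end{proof}

We can now prove our second main result.

\begin{theorem}\label{main}
There are algorithms which, given a finite presentation of a hyperbolic group $G$ and an endomorphism $\p$ of $G$:
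\begin{itemize}
\item[(i)] compute a finite generating set of $\Fix\p$, which is quasiconvex;
\item[(ii)] decide, for $u,v\in G$, whether $g\inv u\p(g)=v$ for some $g\in G$.
\end{itemize}
\end{theorem}

\begin{proof}
Compute a core $L\ge\p^N(G)$. Clearly $\Fix\p\le L$. Every $u$ is twisted conjugate to $\p(u)$, by taking $g=u$. Applying $\p^N$ to a solution, we see that $u$ and $v$ are twisted conjugate in $G$ if and only if $\p^N(u)$ and $\p^N(v)$ are twisted conjugate in $L$. So we may assume that $\p$ is undistorted.

Apply Proposition \ref{bound} with $r=\max\{|u|,|v|\}$. Let $\mathcal A$ be the finite subgraph of the Goldstein--Turner graph spanned by the vertices of length at most $r'$. The label of every path from $u$ to $v$ in $\mathcal A$ represents a solution $g$, and every geodesic word representing a solution labels such a path. This proves (ii).

For $u=v=1$, it shows that $\Fix\p$ is the image of $\pi_1(\mathcal A,1)$, so a spanning tree of the component of $1$ gives generators. Every prefix of a geodesic word representing a fixed element can be completed to a loop by fewer than $|\mathcal A|$ letters. Hence $\Fix\p$ is quasiconvex.
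\end{proof}

\section{Example and open problems}

The following example shows that a core cannot in general be found among the images of the iterates.

\medskip
\noindent{\bf Example.} By the Rips construction \cite{Rip}, there is a torsion-free hyperbolic group $K$ with a subgroup $B=\langle b_1,b_2\rangle$ which is not finitely presented and has undecidable membership problem. Let $G=K*F(s,a_1,a_2)$, and define $\p$ by
$$\p|_K=\mathrm{id},\qquad\p(s)=s^2,\qquad\p(a_i)=sb_is\inv.$$
For every $k\ge1$, normal forms in the free product give
$$\p^k(G)=K*\langle s^{2^k}\rangle*s^{2^{k-1}}Bs^{-2^{k-1}}.$$
None of these groups is finitely presented, and membership in each of them is undecidable. In particular, $G$ is not stably hyperbolic in the sense of \cite{OT}. On the other hand, $L=K*\langle s\rangle$ is a core with $N=1$, and $\Fix\p=K$.

\medskip
We finish with two questions.

\begin{problem}
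Is the conjugacy problem decidable in every ascending HNN extension of a hyperbolic group?
\end{problem}

For free groups this is Logan's theorem \cite{Log}. In view of Theorem \ref{main}, what remains is to decide whether $\p^i(u)$ is conjugate to $\p^j(v)$ for some $i$ and $j$.

\begin{problem}
Is the stable image of an endomorphism of a hyperbolic group computable?
\end{problem}

Mutanguha proved this for free groups \cite{Mut}. In general, the proof of Theorem \ref{orbit} gives a uniform membership test for the stable image, but not a generating set.

\end{document}
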